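\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}{Claim}[thm]
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Clique Minors in Large Highly Connected Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every sufficiently large $t$-connected graph with no $K_t$ minor becomes planar when $t-5$ of its vertices are deleted.
Norin and Thomas announced this around 2010, but proofs have been available only for $t\le 7$.
\end{abstract}

\section{Introduction}

A graph is \emph{$k$-apex} if it can be made planar by deleting at most $k$ vertices.
A $(t-5)$-apex graph has no $K_t$ minor, and joining $K_{t-5}$ to a $5$-connected planar graph gives arbitrarily large $t$-connected examples.

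Is this the only way in which a $t$-connected graph can avoid a $K_t$ minor?
For $t=5$ it is, by Wagner's theorem~\cite{Wagner}.
For $t=6$ the question is a conjecture of J\o rgensen~\cite{Jorgensen}, which is still open.
For large $t$ the answer is no, since there are graphs with connectivity of order $t\sqrt{\log t}$ and no $K_t$ minor~\cite{Thomason}.
Such examples have bounded size, however: B\"ohme, Kawarabayashi, Maharry and Mohar~\cite{BKMM} showed that connectivity $\frac{31}{2}(t+1)$ forces a $K_t$ minor in all sufficiently large graphs.

Kawarabayashi, Norin, Thomas and Wollan~\cite{KNTW1,KNTW2} proved J\o rgensen's conjecture for sufficiently large graphs.
Norin and Thomas then announced an extension to all $t$ (see~\cite{Thomas,FKMPW}), but their proof has not appeared.
The case $t=7$ was recently settled by Erginsoy~\cite{Erginsoy}.
Our main result is the general statement.

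\begin{thm}\label{main}
For every $t\ge5$ there is an integer $N$ such that a $t$-connected graph on at least $N$ vertices has no $K_t$ minor if and only if it is $(t-5)$-apex.
\end{thm}

The Four Colour Theorem and Euler's formula give the following consequence.

\begin{cor}
For $t\ge5$, every sufficiently large $t$-connected graph $G$ with no $K_t$ minor is $(t-1)$-colourable, has a vertex of degree $t$, and has at most $(t-2)|G|-\binom{t-1}{2}$ edges.
\end{cor}

Our starting point is the proof by Fr\"ohlich, Kawarabayashi, M\"uller, Pott and Wollan~\cite{FKMPW} that large $(2k+3)$-connected graphs of bounded tree-width are $k$-linked.
From it we take stable decompositions (which go back to~\cite{BMM,KNTW1}), the use of token games, compressed linkages, Lemmas~\ref{tails} and~\ref{sheet}, and the idea of orienting a tree towards its rich parts.
Paths that return around the decomposition are also used in~\cite{KNTW1,Erginsoy}.
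The argument of~\cite{FKMPW} has spare connectivity, and here there is none.
The main new ingredients are the token schedules of Section~\ref{sec:tokens} and the analysis in Section~\ref{sec:exact} of decompositions whose cuts have size exactly~$t$.

\section{Outline}

A large graph of bounded tree-width contains a long \emph{strip}, a row of bags crossed by boundedly many disjoint paths.
The connections between these paths are the same in every bag and are recorded by a graph $\Gamma$ (Section~\ref{sec:strips}).
We trace branch sets by moving tokens on $\Gamma$, and let some tokens leave at one end of the strip and return at the other (Section~\ref{sec:tokens}).

If this does not produce $K_t$, we reroute the paths (Section~\ref{sec:relink}) so that all other vertices lie in planar pieces (Section~\ref{sec:rural}).
Counting then either contradicts the connectivity, or shows that $t-6$ or more vertices dominate a planar piece.
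The second outcome is handled in Sections~\ref{sec:rural} and~\ref{sec:frames}.
One case, in which the tokens fall short by a single edge, needs a separate argument (Section~\ref{sec:exact}).
Section~\ref{sec:proof} carries out the count, and then treats large tree-width by applying the same count along a vortex.

\paragraph{Conventions.}
We fix $t\ge6$ and suppose that Theorem~\ref{main} fails.
Then there is a sequence of $t$-connected graphs of increasing order that have no $K_t$ minor and are not $(t-5)$-apex.
Throughout, $G$ is a member of this sequence, and we pass to subsequences without comment.
A quantity is \emph{bounded} if it is bounded along the sequence, and \emph{large} if it tends to infinity.
We write $x\ls y$ for $x\le y+O(1)$.

Given $Z\subseteq V(G)$, a connected set in $G-Z$ is \emph{red} if it is adjacent to every vertex of $Z$.
A $K_{t-|Z|}$ model with red branch sets extends to a $K_t$ model if $Z$ can be \emph{joined up}, that is, if its pairs can be joined by internally disjoint paths avoiding the model.
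It is also enough to have $|Z|$ further disjoint red sets, which we call \emph{spares}.

A \emph{society} $(F,\Omega)$ is a graph $F$ with a cyclically ordered vertex set $\Omega$.
It is \emph{rural} if $F$ can be drawn in a disc with $\Omega$ on the boundary in this order.
A \emph{cross} is a pair of disjoint $\Omega$-paths with alternating ends.

\begin{thm}[Two Paths Theorem~\cite{GM9}]\label{2paths}
If $(F,\Omega)$ has no cross, then $F-\Omega$ contains disjoint, pairwise non-adjacent connected sets \emph{(pieces)}, each with at most three neighbours \emph{(ports)}, such that the society becomes rural when each piece is replaced by a clique on its ports.
The triangles added may be assumed to bound faces.
\end{thm}

\begin{lem}[\cite{FMW}]\label{k4}
If a graph contains a cycle through $a,b,c,d$ in this order, and also disjoint $a$--$c$ and $b$--$d$ paths, then it has a $K_4$ minor rooted at $a,b,c,d$.
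\end{lem}

\section{Stable Strips}\label{sec:strips}

A \emph{strip} is a subgraph $G^*\subseteq G$ with nested separations whose separators $S_0,\dots,S_n$ have the same bounded size.
Here $n$ is large, $G^*$ lies between $S_0$ and $S_n$, and $G^*$ contains a \emph{linkage} of $|S_0|$ disjoint $S_0$--$S_n$ paths.
Each path is required to be a single vertex (an \emph{apex}) or to meet the separators in distinct vertices (a \emph{lane}), and there must be a lane.
The \emph{bags} are the subgraphs between consecutive separators.
A vertex outside $S_0\cup S_n$ is \emph{open} if it is incident with an edge not in $G^*$, and the strip is \emph{closed} if no vertex is open.
A \emph{bridge} is a component of the graph obtained by deleting the linkage from $G^*$.

Suppose we have a large number of nested separations of bounded order.
By Ramsey's theorem we may assume that the least order $q$ of a separation between the $i$th and the $j$th does not depend on $i<j$.
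Choose separations of order $q$ between disjoint pairs of indices, far apart.
By Menger's theorem they are linked, and after another use of Ramsey's theorem each path is an apex or a lane.
We call this \emph{extraction}.
Every new bag contains some of the original separations.

\begin{lem}\label{closedexists}
If $G$ has bounded tree-width, then it has a closed strip.
\end{lem}
\begin{proof}
No bounded set leaves a large number of components, since $t$ of these would have the same neighbourhood and give a $K_{t,t}$ minor.
So a tree-decomposition of bounded width, with no bag contained in another, has a long path.
Apply extraction to the separations along it.
By the first sentence, not every path of the linkage is an apex.
\end{proof}

Label the vertices of each $S_i$ by the paths of one fixed linkage.
Any linkage from $S_i$ to $S_j$ then induces a permutation of the labels.
It also has a \emph{bridge graph}, in which two paths, labelled by their left ends, are adjacent if an edge or a bridge joins them.
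The \emph{view} of two lanes is the graph left when all other paths of the linkage are deleted.
The two lanes \emph{twist} if their view contains disjoint paths from the left end of each to the right end of the other.

\begin{lem}\label{stable}
After merging bags, there is a graph $\Gamma^*$ on the labels with the following properties.
\begin{enumerate}[(i)]
\item Every bag has a linkage with the identity permutation and bridge graph $\Gamma^*$.
\item Every linkage between two separators induces an automorphism of $\Gamma^*$, and its bridge graph is contained in $\Gamma^*$.
\item A twist that occurs for some linkage occurs in every bag, for some linkage of that bag.
\end{enumerate}
The same holds if we only admit linkages containing certain prescribed lanes.
\end{lem}
\begin{proof}
Colour $i<j$ by the set of triples (permutation, bridge graph, set of twists) that arise from linkages between $S_i$ and $S_j$.
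By Ramsey's theorem we may assume there is only one colour, which gives (iii).
The permutations are closed under composition, so they form a group.
Let $\Gamma^*$ be the union of the bridge graphs.
Preceding a linkage by another one shows that $\Gamma^*$ is invariant under the group, which gives (ii).
Following a linkage by one with the inverse permutation realises any given edge with the identity permutation.
Concatenating such linkages gives (i).
\end{proof}

From now on we fix a component $\Gamma$ of the graph that $\Gamma^*$ induces on the lanes, and ignore the other components and their bridges.
We write $Z_\alpha$ for the set of apexes adjacent to a lane $\alpha$ in $\Gamma^*$, and $Z_S=\bigcup_{\alpha\in S}Z_\alpha$.
Strips that are not closed occur only in Section~\ref{sec:large}, and there $|\Gamma|\ge t$.

\begin{lem}\label{return}
Let $S$ be a set of $q$ lanes of $\Gamma$ and let $Z\subseteq Z_\Gamma$.
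Fix a stretch of bags far from both ends of the strip.
Delete from $G$ the set $Z$, and the vertices inside the stretch that lie in bridges or on lanes of $S$.
What remains contains $\min\{q,\,t-|Z|-q\}$ disjoint \emph{return paths} from the right ends to the left ends of the lanes of $S$ in the stretch.
\end{lem}
\begin{proof}
Otherwise a smaller set $X$ separates these ends.
Some lane of $S$ avoids $X$.
On each side of the stretch choose a bag that meets $X$ only in apexes.
Since $\Gamma$ is connected, $X$ separates the two bags.
So $X$ contains $Z_\Gamma\setminus Z$ and, between the two bags, a vertex of each of the other $|\Gamma|-q$ lanes.
If $|\Gamma|\ge t$, this is already a contradiction.
If the strip is closed, then the rest of $X$, together with $Z_\Gamma$ and a cross-section of the lanes of $\Gamma$, separates the two bags in $G$.
This set has at most $|X|+|Z|+q<t$ vertices.
\end{proof}

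All counts below refer to a \emph{sector}, the part of the strip between two separations of bounded order that are a large number of bags apart.
We write $n_\alpha$ for the number of vertices of the lane $\alpha$ in the sector.
This number is large.
The \emph{degree} of a vertex in a strip does not count edges to apexes, unless we say so.

\section{Token Movements}\label{sec:tokens}

Place tokens on the lanes of a connected subgraph $\Gamma'\subseteq\Gamma$, at most one on each lane.
Read the strip from left to right, spending a few bags on each of the following steps.
A token may be born on a free lane, may die, or may move to an adjacent free lane.
It may be \emph{replaced} by a new token on the same lane.
It may \emph{touch} an apex adjacent to its lane, or another token that it can reach through free lanes.

By Lemma~\ref{stable}(i) the tokens trace disjoint connected sets, and these are adjacent whenever one token touches or replaces another.
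Call $\Gamma'$ \emph{$r$-mixing} if every placement of $r$ tokens can be moved to every other.

\begin{thm}[\cite{Wilson,KMS}]\label{mix}
\begin{enumerate}[(i)]
\item A $2$-connected graph on $r+1$ vertices that contains a triangle is $r$-mixing.
\item Let $h\ge2$. A connected graph on $r+h$ vertices, other than a cycle, is $r$-mixing unless it has a path on $h$ cut-vertices whose edges are cut-edges and whose inner vertices have degree $2$.
\end{enumerate}
\end{thm}

Suppose $r$ tokens are present.
A \emph{$b$-transition} kills $b$ of them, say $o_1,\dots,o_b$, creates tokens $n_1,\dots,n_b$, and makes every $o_i$ adjacent to every $n_j$.
A \emph{weak $3$-transition} may omit one of the nine adjacencies.

\begin{lem}\label{trans}
Let $\Gamma'$ be $r$-mixing with $r+h$ lanes.
\begin{enumerate}[(i)]
\item For $r\ge2$ it has a $2$-transition if it contains a triangle, or if $h\ge2$ and it contains a claw.
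\item For $r\ge3$ it has a weak $3$-transition in each of the following cases: it contains $K_4$; $h\ge2$ and it contains $K_{1,4}$; it is still $r$-mixing after a leaf is deleted; it contains two twisting lanes with two common neighbours.
\item For $r\ge3$ it has a $3$-transition if it contains two twisting lanes in a $K_4$, or if $h\ge3$ and it contains the six-vertex tree with two adjacent vertices of degree $3$.
\end{enumerate}
\end{lem}
\begin{proof}
Park the other tokens outside the subgraph in question.
For (i) and the first three cases of (ii), let $n_1$ be born on a free lane and touch all the $o_i$.
In the star we use its leaves, and in the third case $n_1$ is born on the deleted leaf.
Now replace $o_1$ by $n_2$ and let $n_2$ touch the remaining $o_i$.
In (ii), then replace $o_2$ by $n_3$, which touches $o_3$.
Finally the last old token dies.

If two lanes twist, apply Lemma~\ref{k4} to their view, with the two left ends joined and the two right ends joined.
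This shows that two tokens on these lanes can be replaced by two new ones, with all four adjacencies, without using another lane.
Put $o_1,o_2$ on the twisting lanes and $o_3,n_1$ on two common neighbours.
Only $o_3n_1$ can be missing, and in a $K_4$ it is not.

In the tree, put $o_1,o_2$ on the leaves at one centre $u$, and $o_3,n_1$ on the leaves at the other centre $v$.
Let $n_1$ touch all $o_i$, and let $n_2$ be born on $v$ and do the same.
Let $n_3$ be born on $u$ and touch $o_1$ and $o_2$, which then die.
Move $n_2,n_3$ to the vacated leaves and let $n_3$ touch $o_3$.
\end{proof}

\begin{lem}\label{schedule}
Let $\Gamma'$ be $r$-mixing with a $2$-transition and a $b$-transition, where $b\in\{2,3\}$, and let $Z\subseteq Z_{\Gamma'}$.
\begin{enumerate}[(i)]
\item If there are $r'\le r+1-b$ return paths, then $|Z|+r+r'+b<t$.
\item If $|\Gamma'|\le r+b$, then $|Z|+2r+1<t$.
\item Suppose that $|\Gamma'|\le r+b$, and that $r-b$ is even or there is a weak $3$-transition.
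If $b=2$, suppose also that $Z$ can be joined up while $r$ tokens are present.
Then $|Z|+2r+2<t$.
\end{enumerate}
\end{lem}
\begin{proof}
We use tokens $y_1,\dots,y_{r'}$, one for each return path, and $x_1,\dots,x_{r+b}$.
Whenever at most $r$ tokens are present, we let all of them touch one another and all of $Z$.
Start with the $y_i$, and let $x_1,\dots,x_{r-r'}$ be born.
In the first phase replace $y_i$ by $x_{r-r'+i}$ for $i=1,\dots,r'$.
Next exchange $x_1,\dots,x_b$ for $x_{r+1},\dots,x_{r+b}$ by a $b$-transition.
In the second phase replace $x_{b+i}$ by $y_i$ for $i=1,\dots,r'$.
Finally move each $y_i$ to its return path.

The $x_j$ are pairwise adjacent, and $y_i$ is adjacent to $x_j$ if $j\le r-r'+i$ or $j\ge b+i$.
So we have a clique when $r'\le r+1-b$.
If $r'<r$, temporary extra tokens at the start provide spares.
This proves (i), and Lemma~\ref{return} gives (ii).

For (iii) take $r'=r+2-b$.
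If $t\le|Z|+2r+2$, then by (ii) equality holds, so Lemma~\ref{return} supplies the return paths.
Now $y_i$ misses only $x_{i+b-1}$.
Performing steps $i$ and $i+1$ as one $2$-transition repairs $y_i$ if this is done in the first phase, and repairs $y_{i+1}$ if it is done in the second.
If $r'$ is even, pair the steps as $12,34,\dots$ in both phases.
If $r'$ is odd, perform steps $1,2,3$ of the first phase as a weak $3$-transition, which repairs $y_1$ and $y_2$.
Then pair $45,67,\dots$ in the first phase and $23,45,\dots$ in the second.
\end{proof}

Note that two apexes adjacent to a common lane can always be joined, by keeping that lane free for a while.

\begin{lem}\label{small}
\begin{enumerate}[(i)]
\item If $\alpha\beta\in E(\Gamma)$, then $|Z_\alpha|\le t-4$ and $|Z_\alpha\cup Z_\beta|\le t-3$.
\item If $\alpha\beta\gamma$ is a path in $\Gamma$, then $|Z_\beta|\le t-5$ and $|Z_\alpha\cup Z_\beta|\le t-4$.
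\item If $\alpha$ lies in a claw of $\Gamma$, then $|Z_\alpha|\le t-7$.
\end{enumerate}
\end{lem}
\begin{proof}
In (i) and (ii), spares are available once the tokens have died.

(i) Move a token from $\alpha$ to $\beta$, let a second be born on $\alpha$, and replace it by a third.
This is a $K_3$ whose tokens all visit $\alpha$.
There is also a $K_2$ whose tokens visit both lanes.

(ii) Move two tokens from $\beta$ to $\alpha$ and to $\gamma$ and let them touch.
Let a third be born on $\beta$ and replace it by a fourth.
This is a $K_4$ whose tokens all visit $\beta$.
For the second bound, let the first two tokens visit both $\alpha$ and $\beta$, and let the third visit $\alpha$ after they die.

(iii) Apply Lemma~\ref{schedule}(iii) to the claw, with $r=b=2$ and $Z=Z_\alpha$.
\end{proof}

\section{Relinkages}\label{sec:relink}

Let $S$ be a set of lanes and $Z$ a set of apexes with $2|S|+|Z|<t$.
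Unless stated otherwise $Z=Z_S$.
Call all other lanes and apexes \emph{foreign}, and call a bridge foreign if it attaches to one of them.
The \emph{region} of $S$ consists of its lanes and the bridges that are not foreign.
We assume that it has no open vertex.

\begin{lem}\label{compress}
The lanes of $S$ can be rerouted within their region so that they are induced and every bridge is foreign.

Suppose also that $S$ is partitioned into $S_1$ and $S_2$, that no lane of $S_2$ has a foreign neighbour in $\Gamma^*$, and that no automorphism of $\Gamma^*$ fixing everything outside $S$ maps a lane of $S_1$ to one of its neighbours.
Then the edges between a lane of $S_1$ and any other lane of $S$ form a forest.
Moreover, if $X$ is the set of vertices on $S_1$ with a neighbour on $S_2$, then
\[(t-|Z|-2|S_2|-|S_1|)\,n_\beta\ls|X|\qquad\text{for all }\beta\in S_2.\]
\end{lem}
\begin{proof}
Reroute so that the region is minimal.
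A \emph{mark} is a vertex of the region adjacent to a foreign lane, apex or bridge.
If a linkage of the region avoided a mark, then that mark would join a foreign bridge and the region would shrink.
So every mark lies in a separator of size $|S|$ between the two ends of the region.
By \cite[Lemma~3.1]{FKMPW} some nested family of such separators covers all marks.
Extend it to a maximal family $T_0,\dots,T_k$.
The vertices strictly between $T_i$ and $T_{i+1}$ have at most $2|S|+|Z|<t$ neighbours, so there are none.
This proves the first assertion.

The \emph{life} of a vertex $v$ is the interval of all $i$ with $v\in T_i$.
Consider the lanes that move from $T_i$ to $T_{i+1}$.
Draw an arc from $\beta$ to $\gamma$ if the old vertex of $\beta$ is adjacent to the new vertex of $\gamma$.
By maximality of the family this digraph is strongly connected, and rerouting along a directed cycle gives a linkage.
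By Lemma~\ref{stable}(ii), a lane of $S_1$ therefore always moves alone.
So a vertex on it is adjacent only to vertices of other lanes of $S$ whose lives meet its own, and for two such lanes the pairs of intersecting lives form a forest.

For a vertex $v$ of $\beta\in S_2$, consider the vertices on $S_2$ whose lives lie within that of $v$, and let $F_v$ be their component containing $v$.
Its neighbours on $S_2$ lie in the separators just before and just after the life of $v$.
So $F_v$ has at least $t-|Z|-2|S_2|$ neighbours in $X$, and their lives meet that of $v$.
The sets $F_v$ are disjoint, so only boundedly many meet the boundary of the sector.
Summing over $v$ gives $(t-|Z|-2|S_2|)\,n_\beta\ls|X|+|S_1|\,n_\beta$.
\end{proof}

We call this rerouting \emph{compressing} $S$.
It only enlarges foreign bridges, so disjoint sets can be compressed one after the other.
By Lemma~\ref{small}(i), a single lane can always be compressed if $|\Gamma|\ge2$.
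Doing so preserves its adjacencies in each bag.

\section{Rural Societies}\label{sec:rural}

Let $C$ be a cycle through $\Omega$ in its cyclic order.
A cross is \emph{minimal} if its set of edges outside $C$ is minimal under inclusion.
A \emph{tail} is a maximal subpath of one of its paths that lies in $C$ and contains an end.

\begin{lem}\label{tails}
If we walk along $C$ from a vertex of $\Omega$, then the first vertex of a minimal cross that we meet lies in a tail.
\end{lem}
\begin{proof}
Suppose we first meet the path $A$ of the cross $\{A,B\}$, in a vertex $w$ outside the tails.
Let $z$ be the last vertex of $\Omega$ that we passed.
One of the two halves of $A$ at $w$, extended to $z$, forms a cross with $B$.
This cross uses fewer edges outside $C$.
\end{proof}

\begin{lem}\label{sheet}
Let $\alpha,\beta$ be adjacent lanes that have no common neighbour in $\Gamma$ and are not twins in $\Gamma^*$.
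Suppose both are induced and no bridge attaches to just one lane.
Then the \emph{sheet} induced by $\alpha$, $\beta$ and the bridges attaching to both can be drawn in a disc, with $\alpha$ along the top and $\beta$ along the bottom.
\end{lem}
\begin{proof}
Let $\Omega$ consist of the ends of $\alpha$ and $\beta$, and of all vertices of the sheet with a neighbour outside it that is not in $Z_\alpha\cap Z_\beta$.
Then $\Omega\subseteq\alpha\cup\beta$.
Let $C$ be $\alpha\cup\beta$, closed by two virtual edges.
By Lemma~\ref{small}(i) the society has no pieces.
If it is rural we are done, because every bridge of the sheet attaches to both lanes.
So take a minimal cross $\{A,B\}$.

If both paths run from $\alpha$ to $\beta$, then Lemma~\ref{tails} lets us slide their ends to the ends of the lanes.
This is a twist, so $\alpha$ and $\beta$ are twins.

Suppose $A$ has both ends on $\alpha$, and $B$ joins a vertex $y$ between them to $\beta$.
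By Lemma~\ref{tails}, $A$ avoids $\beta$ and extends along $\alpha$ to a new lane disjoint from $B$.
For the new linkage, $B$ and the outside neighbour of $y$ join $\beta$ to a lane or apex that is not adjacent to $\beta$ in $\Gamma^*$.
This contradicts Lemma~\ref{stable}(ii).

Suppose all four ends are on $\alpha$.
Then the cross avoids $\beta$.
It contains a vertex of a bridge, so some path $T$ avoiding $\alpha$ joins it to $\beta$, and we extend $T$ along $\beta$ to $\Omega$.
Exchanging a suitable half of $A$ or $B$ for $T$ gives a cross.
Take a minimal cross within its edges outside $C$.
By the minimality of $\{A,B\}$ it uses $T$, so it has exactly one end on $\beta$.
This is the previous case.
\end{proof}

Let a sheet have $N$ vertices off its lanes, and let $F_\alpha$ count the edges from $\alpha$ to the rest of the sheet.
Add a vertex joined to all of $\alpha$ and one joined to all of $\beta$.
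Euler's formula, in its general and its bipartite form, gives
\begin{equation}\label{euler}
F_\alpha+F_\beta+\sum_{v\notin\alpha\cup\beta}(\deg v-6)\ls2n_\alpha+2n_\beta,
\qquad F_\alpha\ls n_\alpha+n_\beta+2N.
\end{equation}
The first inequality also holds for a chain of consecutive sheets with outer lanes $\alpha$ and $\beta$.

\begin{lem}\label{zone}
Let $S$ be an independent set of lanes.
Let $I$ be a set of lanes or a single apex, such that every lane adjacent to $I$ lies in $S\cup I$.
First compress the lanes in $S\cup I$, where no foreign apex is in $I$ or adjacent to $I$.
Then compress a set of lanes containing $S$, with $I$ foreign.
Let $R$ be induced by the lanes of $S$ and the bridges attaching to $I$, and let $X\subseteq V(R)$ be the set of neighbours of $I$.
Then
\[\sum_{v\in R}\deg_R v\ls 6|R|-2|X|-2\sum_{\gamma\in S}n_\gamma.\]
\end{lem}
\begin{proof}
Consider the component of $R$ containing $\gamma\in S$.
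Add a vertex $x$ joined to its vertices in $X$.
Add a vertex $y$ joined to those vertices of $\gamma$ that are adjacent, directly or through a bridge, to a lane or apex foreign in the first step.
No $x$--$y$ path is disjoint from a path between the ends of $\gamma$, as this would give $I$ a new neighbour.
So Theorem~\ref{2paths} applies, and by connectivity every piece has $x$ or $y$ as a port.

If $y$ is a port, then $\gamma$ passes through the piece and uses the other two ports.
Every vertex off $\gamma$ is joined to $x$ avoiding $\gamma$, so the piece is a subpath of $\gamma$.

If $x$ is a port, then the piece meets a lane $\gamma'$ of $S$ as it was after the first step, and $\gamma'$ uses the other two ports.
At that time every bridge was foreign, so the piece is a subpath of $\gamma'$.

Both paths are induced, so the whole graph is planar.
Nothing lies on the side of $\gamma$ facing $y$, so we may join $y$ to all of $\gamma$.
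Now apply Euler's formula.
\end{proof}

A \emph{ribbon} in a graph $H$ consists of a cycle $C$, disjoint subpaths $P,Q$ of $C$, and a component $M$ of $H-C$ partitioned into a large number of connected sets $M_1,\dots,M_n$.
We require that $C$, $M$ and the edges between them can be drawn in a disc bounded by $C$, with $P$ at the top, $Q$ at the bottom and the $M_i$ in order from left to right.
Each $M_i$ has neighbours on both $P$ and $Q$, and only $M_1$ and $M_n$ have other neighbours on $C$.
If $|i-j|\ge2$, then $M_i$ and $M_j$ have no common neighbour on $C$.
A \emph{column} is a set $M_i$ together with the subpaths of $P$ and $Q$ spanned by its neighbours.

\begin{lem}\label{ribbon}
Let $H=G-Z$ contain a ribbon.
\begin{enumerate}[(i)]
\item Suppose $|Z|=t-5$ and every $M_i$ is red.
Suppose two disjoint paths join the left ends of $P,Q$ to their right ends, otherwise avoiding $P\cup Q\cup M$.
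Then $H$ is planar.
\item Suppose $|Z|=t-4$ and every column contains a red vertex of $Q$.
Suppose $Q$ is induced, its inner vertices have no neighbours in $H$ outside $Q\cup M$, and some path joins its ends, otherwise avoiding $P\cup Q\cup M$.
Then $H$ can be drawn in the plane with $Q$ on a face.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Omega=N_H(M)$, ordered by $C$.
If $(H-M,\Omega)$ is rural we are done.
Otherwise take a minimal cross, and a long run of columns containing none of its ends.
By Lemma~\ref{tails} the cross avoids this run.
By symmetry, at most two of its ends lie to the right of the run.
In the middle of the run we choose four disjoint red sets $R_1,\dots,R_4$ and a set $D$ whose neighbours all lie in them.

In (i), take $M_j,\dots,M_k$ with $k-j=t+10$, and let $D=M_{j+2}\cup\dots\cup M_{k-2}$.
Cut each of the subpaths of $P$ and $Q$ spanned by these columns in two, so that $B=M_{j+2}\cup\dots\cup M_{j+6}$ is adjacent to all four parts.
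Let $R_1,\dots,R_4$ be the upper left, upper right, lower right and lower left parts, enlarged by $M_{j+1}$, $M_{k-1}$, $M_k$ and $M_j$ respectively.

In (ii), take consecutive subpaths $R_1,R_2,D,R_3,R_4$ of $Q$, each with many red vertices.
Consider the sets $M_i$ adjacent to $R_2\cup D\cup R_3$.
Add their left half to $R_2$ and their right half to $R_3$.

Delete $D$ and contract each $R_i$ to a root $r_i$, obtaining $H'$.
In both cases $H'$ has a cycle through $r_1,\dots,r_4$ in order.
If it also has disjoint $r_1$--$r_3$ and $r_2$--$r_4$ paths, then Lemma~\ref{k4} gives a red $K_4$.
In (i) the set $B$ extends it to a red $K_5$, and in both cases $D$ contains spares.
So there are no such paths, and Theorem~\ref{2paths} applies to $H'$ with the $4$-cycle $r_1r_2r_3r_4$ added.

In this graph both $P$ and $Q$ still continue past the roots, using the edge $r_1r_4$ in (ii).
By Lemma~\ref{tails} we can slide the right-hand ends of the cross along them to vertices of $\Omega$ in the left part of the run.
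Close the left arc of $C$ through a column beyond these vertices.
By Lemma~\ref{k4} we get a $K_4$ rooted at the four ends, and the part of $M$ further left extends it to a $K_5$.
So some piece $Y$ contains a branch set of this $K_5$.

Choose a column $W$ without ports of $Y$, between the four ends and the roots.
There are four paths from $W$ to the roots that are disjoint outside $W$.
In (i), two run along $P$ and $Q$, and two use the given return paths.
In (ii), they run along $Q$, through $M$, along $P$, and along the given path.
Hence $W$ is not contained in $Y$, and so is disjoint from it.

The branch set in $Y$ contains one of the four ends, or is the part of $M$ just mentioned.
So it is joined to $W$ by three paths that avoid the roots, two along $C$ and one through $M$.
These contain all three ports of $Y$.
Thus no root is a port, and $Y$ has only three neighbours in $H$.
But $H$ is $4$-connected.
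\end{proof}

\begin{lem}\label{legs}
Suppose the lanes mentioned satisfy the hypotheses of Lemma~\ref{sheet} on being induced and on bridges.
\begin{enumerate}[(i)]
\item If $\beta$ has degree $2$ in $\Gamma$ and lies on no cycle, then $|Z_\beta|\le t-6$.
\item If $\alpha$ is a leaf adjacent to such a lane $\beta$, then only boundedly many bags contain a vertex of $\alpha$ with $t-4$ apex neighbours.
\item In a closed strip, $|\Gamma|\ge3$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Otherwise $|Z_\beta|=t-5$ by Lemma~\ref{small}(ii).
The two sheets at $\beta$ contain a ribbon of $G-Z_\beta$ with red sets $M_i$.
Lemma~\ref{return} gives two return paths for the three lanes, and we can move their ends to the outer two.
By Lemma~\ref{ribbon}(i), $G$ is $(t-5)$-apex.

For (ii) and (iii) we first show:
\begin{quote}
$(*)$ If $\alpha$ is a leaf with neighbour $\beta$, $Z=Z_\alpha$ has size $t-4$, and $\alpha\beta$ is a sheet, then $H=G-Z$ has no plane drawing with a long part of $\alpha$ on a face.
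\end{quote}
Suppose it has, and let $F$ be the cycle bounding this face.
Each $z\in Z$ has a neighbour off $F$, for otherwise $G-(Z\setminus\{z\})$ is planar.
By Lemma~\ref{return} and planarity there are disjoint cycles through $\alpha$ and through $\beta$.
The second is disjoint from $F$.
As $H$ is $3$-connected, $H-F$ is connected, so we can join each of the chosen neighbours to this cycle by a path in $H-F$.
In a stretch of the sheet avoiding these paths, divert $F$ through $\beta$.
This frees spares on $\alpha$.
Three red arcs of the diverted cycle, and the rest of the second cycle together with the paths, form a red $K_4$.
This proves $(*)$.

(ii) Otherwise $|Z_\alpha|=t-4$ and $Z_\beta\subseteq Z_\alpha$, by Lemma~\ref{small}.
The two sheets at $\beta$ contain a ribbon with $Q\subseteq\alpha$, and Lemma~\ref{return} gives one return path for the three lanes.
Now Lemma~\ref{ribbon}(ii) contradicts $(*)$.

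(iii) Two cross-sections and $Z_\Gamma$ separate $G$, so $2|\Gamma|+|Z_\Gamma|\ge t$.
A single lane therefore gives a red $K_2$ with spares, and hence $K_t$.
Let $\Gamma=\alpha\beta$.
If $Z_\alpha=Z_\beta$, then $\alpha$ with a return path gives a cycle, and a part of $\beta$ completes a red $K_4$.
So $\alpha\beta$ is a sheet.
If $|Z_\alpha|,|Z_\beta|\le t-5$, then $|Z_\alpha\cap Z_\beta|\le t-6$, and the degrees contradict~\eqref{euler}.
So we may assume that $Z=Z_\alpha$ has size $t-4$.
By Lemma~\ref{small}(i) there is at most one further apex $v$.

Delete from $G-Z$ the interior of a long stretch.
Consider the society on its four ends and $v$, with $v$ between the ends of $\beta$.
By $(*)$ it has a cross.
A path of the cross that ends in $v$ can be continued to $\beta$ inside the stretch, after moving the other path to $\alpha$ if necessary.
So a shorter stretch has two return paths that interchange $\alpha$ and $\beta$.
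Start with $y_1$ on $\alpha$ and $y_2$ on $\beta$.
Replace $y_1$ by $x_1$ and $y_2$ by $x_2$.
Let $x_1$ die, let $x_2$ visit $\alpha$ and go back, and collect spares on $\alpha$.
Finally let $y_2$ be born on $\alpha$ and replace $x_2$ by $y_1$.
This is a red $K_4$.
\end{proof}

\section{Frames with Short Boundary}\label{sec:frames}

A \emph{frame} consists of a set $Z$ of at most $t-6$ vertices and a subgraph $K$ of $H=G-Z$ drawn in a compact connected surface $\Sigma$.
The surface has bounded genus and boundedly many boundary components, called \emph{cuffs}.
The drawing meets the boundary in a set $\Omega$ of vertices, and every edge of $H$ at a vertex of $K-\Omega$ belongs to $K$.
So the vertices of $K-\Omega$ have degree at least $6$ in $K$.
Let $J$ be the rest of $H$, including $\Omega$.
A \emph{curve} meets $K$ only in vertices, and its length is their number.

We use the following isoperimetric fact.
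Let a plane graph have an outer cycle of length $\ell$, and let all its inner vertices, with at most one exception, have degree at least $6$.
Then it has $O(\ell^2)$ vertices.
Without an exception this is the area theorem for $(6,3)$-maps~\cite[Section~V.6]{LS}.
In general, triangulate and take the six-fold cover branched at the exceptional vertex.

\begin{pro}\label{short}
There is no frame with $|\Omega|$ bounded and $|K|$ large.
\end{pro}
\begin{proof}
By Euler's formula, $K$ has bounded degrees and is only boundedly many edges short of a triangulation, and all but boundedly many of its vertices have degree $6$.
So $|Z|=t-6$ and these vertices are red.
Adding small cuffs, we may assume that all vertices of $K-\Omega$ are red and have degree $6$, and that all faces away from $\Omega$ are triangles.

Cutting along a curve of bounded length and keeping a large component preserves these properties.
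Choose such a frame with least genus, and then with the least number $k$ of cuffs.
If the genus is positive, the face-width is large, even after $\Omega$ and some spares are deleted.
Then $K$ has a red $K_6$ minor by~\cite{GM7}.
So the genus is zero, and $k\ge2$ by the isoperimetric fact.

By minimality, distinct cuffs are a large distance apart.
Also, if $k\ge3$, then every closed curve of bounded length that separates two cuffs has a side of bounded size.
So each cuff is separated from all the others by any prescribed number of nested cycles, of bounded length and at bounded distance.
In particular we may assume that the cuffs are cycles of $K$ and that $K$ triangulates $\Sigma$.

An \emph{annulus} is the part of $K$ spanned by sufficiently many nested induced cycles that are disjoint from the cuffs and have no cuff between them.
Given $c\le5$ disjoint paths across it, we can reroute so that they form a cylindrical grid with many nested cycles (see \cite[Lemma~2.2]{Erginsoy}).
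We then play tokens on these $c$ lanes, and spares are plentiful.
A \emph{jump} is a path in $J$ between different cuffs.

\begin{clm}\label{twojumps}
No two disjoint jumps lead from one side of an annulus to the other.
\end{clm}
\begin{proof}
As $K$ is a triangulation, there are three lanes, and the jumps extend to two return paths.
Three $2$-transitions on the triangle of lanes take $y_1,y_2$ to $x_1,x_2$, then to $x_3,x_4$, and then back to $y_1,y_2$.
This is a red $K_6$.
\end{proof}

Fix a cuff and an annulus of bounded size around it.
By Claim~\ref{twojumps} some vertex $v\in J$ meets all jumps from this cuff.
For any such $v$, the annulus divides the rest of $H-v$ into an inner society $H_1$ and an outer society $H_2$.
Write $H_i+v$ for $H_i$ together with $v$ and its edges to $H_i$.

\begin{clm}\label{caps}
$H_1+v$ is rural, and $k\ge3$.
\end{clm}
\begin{proof}
Since $H$ is $6$-connected, the annulus has five lanes.
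We first show that a non-rural side, with or without $v$, provides a cross on any four of the lanes.
Include the annulus up to its sixth cycle, and take the four lane vertices on that cycle as the society.
Suppose there is no cross.
A piece other than $\{v\}$ must meet the sixth cycle, by connectivity.
It then avoids the fifth cycle, since otherwise the two cycles or the four lanes would give it four ports.
So the side and the first few layers of the annulus form a planar graph.
These layers are triangulated, so the side lies in the face bounded by the first cycle and is rural.

Next, there are no disjoint crosses on the two sides.
For a cross on one side gives pairwise adjacent tokens $1,2,3,4$ in cyclic order, with a free lane between $4$ and $1$.
Let $a$ be born on that lane.
Then replace $1$ by $b$, $2$ by $c$ and $3$ by $d$ in turn, each new token touching the next old one.
The other cross joins $a$ to $c$ and $b$ to $d$, and this gives a red $K_6$.

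By the isoperimetric fact, $H_2+v$ is not rural.
Hence $H_1$ is rural.
If $H_1+v$ is not rural, then $H_2$ is rural too, so $H-v$ is planar and $G$ is $(t-5)$-apex.
Thus $H_1+v$ is rural.
If $k=2$, it combines with $K$ to give a large plane graph bounded by the other cuff, contrary to the isoperimetric fact.
\end{proof}

Suppose there are no two disjoint jumps.
We apply Mader's theorem on paths between classes of vertices~\cite{Mader}, in the form given in~\cite{RST}.
As $H$ is $6$-connected, it says that either one vertex meets all jumps, or there are three vertices, attached to three different cuffs, such that every jump uses an edge between them.
In the first case, Claim~\ref{caps} shows that deleting this vertex makes $H$ planar.
In the second, it shows that deleting at most three edges makes $H$ planar, which is impossible with minimum degree $6$.

So there are two disjoint jumps.
By Claim~\ref{twojumps} they join four distinct cuffs, say $1$ to $2$ and $3$ to $4$.
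Put a new vertex in each cuff, joined to its boundary.
We may assume that $1,3$ is a closest pair in $\{1,2\}\times\{3,4\}$.
Then a shortest path $T$ from $1$ to $3$ has large distance from $2$ and $4$.

Fix $L$.
Since $T$ is a shortest path, every cycle in its $L$-neighbourhood is a sum modulo $2$ of closed walks of length at most $4L+2$ in that neighbourhood.
None of these separates $2$ from $4$, since both sides would be large.
So $2$ and $4$ lie in the same component of the complement of the neighbourhood, and the distance layers contain $L$ nested cycles separating them from $T$.
For suitable $L$, many consecutive ones have no cuff between them.
This contradicts Claim~\ref{twojumps}.
\end{proof}

\section{Exact Strips}\label{sec:exact}

\begin{pro}\label{exact}
In a closed strip, $\Gamma$ is not a $2$-connected graph containing a triangle.
\end{pro}
\begin{proof}
Suppose it is, and let $m=|\Gamma|$.
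Lemma~\ref{schedule}(ii) with $r=m-1$ gives $2m+|Z_\Gamma|\le t$, and connectivity gives equality.
Twisting lanes are adjacent twins, so if $m\ge4$ they have at least two common neighbours.
There are two cases.

\emph{Case I: any two apexes in $Z_\Gamma$ are adjacent to a common lane.}
By Lemmas~\ref{trans} and~\ref{schedule}(iii), $m$ is even, $\Gamma$ contains no $K_4$, and there is no twist.

\emph{Case II: there are $z,z'\in Z_\Gamma$ adjacent to no common lane.}

\begin{clm}\label{notwist}
In Case II, each of $z,z'$ is adjacent to at least two lanes, and there is no twist.
\end{clm}
\begin{proof}
Suppose $z$ is adjacent only to $\alpha$.
Apply Lemma~\ref{zone} with $S=\{\alpha\}$ and $I=\{z\}$, compressing all lanes in the second step.
By Lemma~\ref{compress} each other lane $\beta$ has $n_\beta\ls n_\alpha/2$, and so sends at most $\frac32n_\alpha+O(1)$ edges to $\alpha$.
The vertices of $R$ are not adjacent to $z'$, so they have degree at least $2m+2$ if edges to $z$ are counted.
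Hence
\[(2m+2)|R|\ls6|R|-2|X|-2n_\alpha+|X|+\tfrac32(m-1)n_\alpha\le(\tfrac32m+\tfrac52)|R|+\tfrac12|R|,\]
which is false for $m\ge3$.
In particular $m\ge4$.

Suppose $\alpha$ and $\beta$ twist, and let $S$ be the set of their $s\ge2$ common neighbours.
By Lemmas~\ref{trans}(iii) and~\ref{schedule}(iii), $S$ is independent.
We may assume that $z'$ is adjacent to neither $\alpha$ nor $\beta$.
Apply Lemma~\ref{zone} with $I=\{\alpha,\beta\}$.
In the first step we make $z'$ foreign, so that compression is possible.
In the second step we compress all lanes except $\alpha$ and $\beta$.

Lemma~\ref{compress} applies to both steps with $S_1=S$.
In the first step this is because $\alpha$ and $\beta$ have more neighbours in $S\cup I$ than the lanes of $S$ do.
In the second it is because $S$ is independent and is preserved by automorphisms fixing $\alpha$ and $\beta$.
Let $n_S=\sum_{\gamma\in S}n_\gamma$ and $o=m-2-s$.
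We obtain $s\,n_\alpha,\ s\,n_\beta\ls|X|$, and $s\,n_\zeta\ls n_S$ for each of the $o$ remaining lanes $\zeta$.
So, up to $O(1)$, at most $4|X|$ edges go from $R$ to $I$, at most $2o\,n_S$ go to the remaining lanes, and at most $n_S$ go to $z'$.
Counting edges to $z'$, every degree is at least $2m+1$.
Hence
\[(2m+1)|R|\ls6|R|+2|X|+(2o-1)n_S\le\max\{8,\,2m-1\}\,|R|,\]
a contradiction.
\end{proof}

So in both cases $m\ge4$ and there is no twist.
Theorem~\ref{2paths} therefore applies to every view, with its four ends as the society.
Call a linkage \emph{shortest} if it has as few vertices as possible.

\begin{clm}\label{spanning}
A shortest linkage has no bridges.
\end{clm}
\begin{proof}
Consider a non-empty connected set $A$ of vertices off a shortest linkage.
It has \emph{type} $(j,k)$ and \emph{weight} $3j+2k$ if all its non-apex neighbours lie on a set $\Lambda$ of $j$ lanes or in a set $K$ of $k$ further vertices.
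Suppose the claim fails.
Over all shortest linkages, choose $A$ of least weight $w$, and then with $j$ least.
Let $B$ be the bridge containing $A$.

Every non-empty subset of $B$ has at least $\tau$ non-apex neighbours, where $\tau$ is as follows.
\begin{itemize}
\item In Case I, $\tau=2m$. Here $B$ attaches to at most three lanes, so $w\le9$.
\item In Case II, let $\eps=1$ if $B$ attaches to $z$ or $z'$, and $\eps=0$ otherwise.
Then $\tau=2m+2-\eps$.
By Claim~\ref{notwist}, $B$ attaches to at most $m'=m-2\eps$ lanes, so $w\le3m'$.
\end{itemize}
In particular no set of weight at most $w$ has type $(0,k)$.

A vertex $y$ off the linkage has at most three neighbours on each lane.
If it has three on $\alpha$, they are consecutive, say $a_1,a_2,a_3$.
We then call $y$ a \emph{twin on $\alpha$}.
Exchanging $a_2$ for $y$ gives another shortest linkage, and we let $B'$ be its bridge containing $a_2$.
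If $y$ is adjacent to a vertex $b$ of another lane, then $B'$ has no neighbour other than $b$ on that lane, since otherwise there would be a twist.
Suppose $y$ has $f$ neighbours on $\Lambda$, with at least two on each of $d$ lanes and exactly one on each of $s$ lanes.
If $\alpha\in\Lambda$, then $B'$ has type $(m-d-s+1,s)$, and so
\begin{equation}\label{swap}
w\le3m+3-3d-s\le3m+3-f.
\end{equation}

\emph{Suppose $j\ge2$}, and let $\alpha,\beta\in\Lambda$.
No piece $Y$ of their view meets $A$.
Indeed, if $Y$ avoids both lanes, then a component of $A\cap Y$ has type $(j-2,k+3)$.
If $Y$ meets one of them, then that lane uses two ports, and the type is $(j-1,k+1)$.
Both contradict the choice of $A$.

So $A$, together with $\alpha$ and $\beta$ contracted to two adjacent vertices, is planar.
Let $\delta(y)$ be the degree of $y$ in $A$, and let $[\alpha](y)$ be $1$ or $0$ according as $y$ has a neighbour on $\alpha$ or not.
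Then
\begin{equation}\label{avg}
\sum_{y\in A}\bigl(\tfrac12\delta(y)+[\alpha](y)+[\beta](y)\bigr)<3|A|.
\end{equation}
Average over all pairs in $\Lambda$.
We find a vertex $y$ with $\delta=\delta(y)$ that is adjacent to $j'<j(6-\delta)/4$ lanes of $\Lambda$.
In particular $\delta\le5$, and $j'<j$ if $\delta\ge2$.
Also $\tau\le\delta+f+k$.

Consider Case II.
If $\delta\ge4$, then $\delta+3j'+k<4+\frac32m'\le\tau$, which is impossible.
So $\delta\le3$.
If $y$ is not a twin on a lane of $\Lambda$, then $\delta+f+k\le1+2j+k\le2m'+1<\tau$.
So it is such a twin, and \eqref{swap} gives $w\le m+1+\eps+\delta+k$.
On the other hand $w\ge3j'+2k\ge\tau-1+k$ if $\delta\le1$, and $w\ge3j'+3+2k\ge\tau+k$ if $\delta\in\{2,3\}$.
These bounds are incompatible if $\eps=0$.
If $\eps=1$, then $3(m-2)\ge w\ge2m$ gives $m\ge6$, and again they are incompatible.

Consider Case I.
Here $\delta+3j'+k\le10$, so $m=4$, $\tau=8$, and $\Gamma$ is $K_4$ minus an edge $pp'$.
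Let $u,v$ be the other two lanes.
If $j=3$, say $\Lambda=\{u,v,p\}$, we choose $y$ anew by averaging \eqref{avg} over the pairs $up$ and $vp$ only.
If $y$ is adjacent to all three lanes, then $\delta\le1$, so $f\ge7$ and \eqref{swap} gives $w\le8$, although $w=9$.

In all other situations with $j\in\{2,3\}$, the bound $\tau\le\delta+f+k$ forces $w\ge8$ and one of the following.
Either $y$ has three neighbours on one of $p,p'$ and three on one of $u,v$.
Or it has three on one of $u,v$ and at least two on the other.
Make the exchange on the first lane named.
No bridge attaches to both $p$ and $p'$, so $B'$ attaches to at most two lanes.
Its weight is at most $6$, a contradiction.

\emph{So $j=1$}, say $\Lambda=\{\alpha\}$.
Then $k+4<\tau$.
By Menger's theorem and the minimality of $w$, there are $k$ disjoint paths through $B-A$ from $K$ to lanes other than $\alpha$.

Suppose two of these paths end on the same lane $\zeta$, and let a piece $Y$ of the view of $\alpha$ and $\zeta$ meet $A$.
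If $Y$ avoids $\alpha$, then $A\cap Y$ has at most $k+3<\tau$ non-apex neighbours.
Otherwise $Y$ has only one port off $\alpha$, and this port lies on each of the two paths that reaches $Y$.
Then a component of $A\cap Y$ has type $(1,k-1)$.
So no piece meets $A$, and \eqref{avg} holds for $\alpha$ and for $\zeta$ together with the two paths.
It yields a vertex of degree at most $6+(k-2)<\tau$, a contradiction.

So the paths end on distinct lanes.
Thus $k\le2$ in Case I, and $k\le m'-1$ in Case II.
In particular every vertex of $A$ has at least three neighbours in $A$.
Let $W$ be an end-block of $A$, and delete the edges between $A$ and $K$.

We claim that, for some lane $\zeta$, no piece of the view of $\alpha$ and $\zeta$ meets $W$.
Otherwise each $\zeta\ne\alpha$ gives a piece $Y_\zeta$ meeting $W$.
As before it must meet $\alpha$.
So it has two ports bounding an interval of $\alpha$, and at most one further port $c_\zeta$.
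As $W$ is $2$-connected, $W-c_\zeta\subseteq Y_\zeta$.

If $W$ has a vertex that is none of the $c_\zeta$, consider its component in $\bigcap_\zeta Y_\zeta$.
The non-apex neighbours of this set in $G$ lie in $K$, among the $c_\zeta$, or are the two innermost of the interval ports.
If $W$ has no such vertex, then $|W|\le m-1$, and we consider a vertex of $W$ that is not a cut-vertex of $A$.
Either way we have a set with at most $m+1+k$ non-apex neighbours, which is not adjacent to both $z$ and $z'$ in Case II.
This number is less than $2m$ in Case I and less than $2m+1$ in Case II, contrary to connectivity.

So $W\cup\alpha$ can be drawn in the plane with $W$ on one side of $\alpha$.
Let the outer cycle of $W$ have length $b$.
The edges from $W$ to $\alpha$ run without crossings from an arc of this cycle, of length $\ell$ say, to a subpath of $\alpha$.
The other arc shows that this subpath has length at most $b-\ell+2$, as the linkage is shortest.
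So there are at most $b+3$ such edges.
Since $W$ has at most $3|W|-3-b$ edges, the degrees of its vertices in $W\cup\alpha$ sum to at most $6|W|-6$.
Hence some vertex of $W$ that is not a cut-vertex of $A$ has degree at most $5+k<\tau$.
This is the final contradiction.
\end{proof}

Take a shortest linkage.
All vertices lie on induced lanes, and as there is no twist, the edges between two lanes form a forest.
Hence the degrees sum to at most $\sum_\alpha(2+2\deg_\Gamma\alpha)\,n_\alpha+O(1)$.
In Case II every degree is at least $2m+1$, which is impossible.
In Case I every degree is at least $2m$, so $\Gamma$ is complete, although it contains no $K_4$.
\end{proof}

\section{Constructing a Clique Minor}\label{sec:proof}

\subsection{The count}

A \emph{node} of $\Gamma$ is a maximal $2$-edge-connected subgraph with at least three lanes, or a lane of degree at least $3$ that lies on no cycle.
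The remaining edges form \emph{segments}, which are paths joining nodes or leaves through lanes of degree $2$.
A segment is \emph{short} if it is a single edge between two nodes.

We shall compress every lane, alone or within its node, so that each edge of a segment is a sheet.
By Lemma~\ref{legs}(ii) we can choose the sector so that the vertices on leaves have degree at least $5$.
Consider an \emph{end} of a segment at a lane $\alpha$ of a node, and let $F$ count the edges from $\alpha$ into the first sheet.
Put $\theta=2$ if the segment is short and $\theta=\frac53$ otherwise.
The end is \emph{rich} if $F-\theta n_\alpha\to\infty$, and \emph{poor} if $F-\theta n_\alpha\to-\infty$.

\begin{lem}\label{segments}
An end opposite a leaf is poor, and so is an end opposite a rich end.
\end{lem}
\begin{proof}
By Lemmas~\ref{legs}(i) and~\ref{small}(iii), all vertices strictly between the two end lanes have degree at least $6$.
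So \eqref{euler} settles short segments.

Otherwise let $\beta$ be the lane next to $\alpha$, and let the first sheet have $N$ vertices off its lanes.
As $\beta$ lies in a claw, these $N$ vertices and those of $\beta$ have degree at least $7$.
By \eqref{euler} we have $N+\frac12n_\beta\gtrsim\frac12(F-n_\alpha)$.
If the other end is at a lane $\alpha'$ of a node, add the corresponding bound for that end.
The two ends share at most the lane $\beta$, so \eqref{euler} gives $(F-\frac53n_\alpha)+(F'-\frac53n_{\alpha'})\ls0$.

If $\alpha'\ne\beta$ is a leaf, then $F'\gtrsim3n_{\alpha'}$.
If $\alpha'=\beta$ is a leaf, then $F'\gtrsim5n_{\alpha'}$.
Either way $F-\frac53n_\alpha\ls-\frac23n_{\alpha'}$.
\end{proof}

\begin{lem}\label{nodes}
Suppose $\Gamma$ is neither a cycle nor a $2$-connected graph with a triangle.
The lanes can be compressed so that every node has a rich end, or has at least two ends of which none is poor.
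\end{lem}
\begin{proof}
Let the node $K$ have $m$ lanes and $p$ ends, and put $\tau=t-|Z_K|$ and $\sigma=\tau-2m$.
We claim:
\begin{enumerate}[(a)]
\item $\sigma\ge2p-2$;
\item $\sigma\ge2p$ if $K$ has a short segment;
\item $\sigma\ge2p-1$ if $m=1$, or if $p=1$ and $K$ is $2$-connected with a triangle.
\end{enumerate}
Let $\Gamma'$ be $K$ with its $p$ pendant edges.
It is $(m+p-2)$-mixing by Theorem~\ref{mix}, so Lemma~\ref{schedule}(ii) gives (a).
For (b), add two further edges at the far end of the short segment.
The result is $(m+p-1)$-mixing and has a $3$-transition.

For (c) we use Lemma~\ref{schedule}(iii).
If $m=1$, then $p=3$ and $r=2$, or $\Gamma'$ contains $K_{1,4}$, and all apexes of $Z_K$ are adjacent to one lane.
In the other case $K$ itself is $(m-1)$-mixing, so there is a weak $3$-transition if $r\ge3$.
We join up $Z_K$ by parking one token on the leaf and moving an extra token through $K$.

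Now suppose that no end of $K$ is rich.

\emph{Case 1: $\sigma>0$.}
Then $p\ge1$ by connectivity.
Compress $K$, with $S_1$ the set of the $c$ lanes that carry ends.
Let $\alpha\in S_1$ have $n_\alpha$ greatest.
By Lemma~\ref{compress}, the lanes outside $S_1$ have at most $\frac{c}{c+\sigma}n_\alpha+O(1)$ vertices each.
Summing the degrees on $\alpha$, we find that the number of edges from $\alpha$ to the outside of $K$ is at least
\begin{equation}\label{demand}
\Bigl(\sigma+\frac{(m-c)\sigma}{c+\sigma}\Bigr)n_\alpha-O(1).
\end{equation}

If $K$ has a short segment, there are at most $2p\,n_\alpha+O(1)$ such edges, and (b) forces $m=c=1$ and equality.
So suppose it has none.
If $c\ge2$, then $\frac53(p-1)<2p-2$ contradicts \eqref{demand}.
If $m=1$, then $2p-1\le\frac53p$, so $p=3$ and equality holds.
If $c=1$ and $m\ge3$, then $\sigma+\frac{2\sigma}{1+\sigma}\le\frac53p$, so $p=2$ and equality holds.
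In each case of equality, $p\ge2$ and no end is poor.

\emph{Case 2: $\sigma\le0$.}
Then $p\le1$ and $m\ge3$, and there is no short segment.
We derive a contradiction.

Suppose $K$ has a cut-vertex.
Choose an end-block, with cut-vertex $\alpha$ and a set $I$ of $s\ge2$ other lanes, none of which carries an end.
Apply Lemma~\ref{zone} with $S=\{\alpha\}$, compressing $K'=K-I$ in the second step.
By (a), $\tau\ge2s+4$.
So Lemma~\ref{compress} shows that at most $\frac43s|X|+O(1)$ edges join $R$ to $I$.
All vertices of $R-\alpha$ have degree at least $\tau\ge4+\frac43s$.
Subtracting their degrees in Lemma~\ref{zone}, we find at most $\frac43s\,n_\alpha+O(1)$ edges from $\alpha$ to $(R-\alpha)\cup I$.

Now use \eqref{demand} for $K'$, counting $\alpha$ as a lane with an end.
Here $|K'|\ge3$, and $\sigma$ is replaced by $\sigma'\ge2s+2p-2$.
If $p=0$, we get $2s-2+\frac43\le\frac43s$.
If $p=1$ and the end is at $\alpha$, we get $2s+\frac85\le\frac43s+\frac53$.
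If the end is elsewhere, we get $2s\le\frac43s$.
All three are false.

So $K$ is $2$-connected, and by (c) and our hypothesis it has no triangle.
Compress its lanes one by one, so that all its edges are sheets.
By (a), $\tau\ge\max\{8,\,2m+2p-2\}$.
Sum \eqref{euler} over the edges of $K$, to obtain
\[\tau\sum_{\alpha\in K}n_\alpha\ls\sum_{\alpha\in K}(2+2\deg_K\alpha)\,n_\alpha+F,\]
where $F$ belongs to the end if there is one, and is $0$ otherwise.
All degrees in $K$ are at most $m-2$, so this fails if $p=1$.
If $p=0$, then $m\ge5$ and some degree is less than $m-2$, so it fails again.
\end{proof}

The nodes and segments form a tree.
If a node has a poor end or at most one end, then it has a rich end by Lemma~\ref{nodes}.
By Lemma~\ref{segments} this leads to another node with a poor end, and so on for ever.
We refer to this contradiction as the \emph{chain argument}.

\begin{pro}\label{noclosed}
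There is no closed strip.
In particular, $G$ has large tree-width.
\end{pro}
\begin{proof}
By Lemma~\ref{legs}(iii) and Proposition~\ref{exact}, $\Gamma$ has at least three lanes and is not a $2$-connected graph with a triangle.
If $\Gamma$ is a path, then the vertices on its two leaves have degree at least $5$, and all others have degree at least $6$.
This contradicts \eqref{euler}.
If $\Gamma$ is neither a path nor a cycle, the chain argument applies, starting at an extreme node of the tree.

So $\Gamma$ is a cycle with $m\ge4$ lanes.
Let $Z=Z_\Gamma$.
After the lanes are compressed one by one, the sheets form a cylinder.
By Proposition~\ref{short}, $|Z|\ge t-5$.
Contracting the cycle to a triangle and using Lemma~\ref{schedule}(i), we see that $|Z|=t-5$ and that there is no return path.

Hence $m\ge5$, and a stretch of the cylinder divides $G-Z$ into two societies.
As $G-Z$ is not planar, one of them has a cross.
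This gives four pairwise adjacent tokens.
There is a free lane, so we can rotate them until all four are red.
A fifth branch set running around the cylinder completes a red $K_5$, and there are spares beyond it.

The last assertion follows from Lemma~\ref{closedexists}.
\end{proof}

\subsection{Large tree-width}\label{sec:large}

\begin{lem}\label{nogrid}
$G$ does not contain the join of $K_{t-5}$ with a large grid as a minor.
\end{lem}
\begin{proof}
Suppose it does, and take a large wall inside the branch sets of the grid.
By the flat wall theorem~\cite[(9.8)]{GM13}, there is a bounded set $A$ and a large proper subwall $W$ that is flat in $G-A$.
This means the following.
The \emph{compass} of $W$ consists of its perimeter and the component of $G-A$ minus the perimeter that contains the rest of $W$.
It has no two disjoint paths joining opposite corners.

For a subwall $W'$, let $Z(W')$ be the set of vertices of $A$ adjacent to the interior of its compass.
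These sets decrease on subwalls.
So we may assume that they equal one set $Z$ for all subwalls of some height that is large, but small compared with the height of $W$.

Each of the $t-5$ dominating branch sets meets $Z$.
Indeed, it joins two branch sets of the grid that avoid $A$, one inside $W$ and one outside, and so a path leaves the compass through one of its vertices.
If $|Z|\ge t-4$, then the compass contains a red $K_4$ and spares.
So $|Z|=t-5$ and $G-Z$ is $5$-connected.
By Theorem~\ref{2paths} the compass is planar away from the perimeter.
A long horizontal band in it contains a ribbon with red sets $M_i$, and two rows above the band provide return paths.
By Lemma~\ref{ribbon}(i), $G$ is $(t-5)$-apex.
\end{proof}

\begin{thm}[Dvo\v r\'ak and Thomas {\cite[Theorem~12]{DT}}]\label{DT}
Let $F$ be an $a$-apex graph.
Every graph with no $F$ minor is a clique-sum of graphs of the following kind.
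After boundedly many apex vertices are deleted, the graph is embedded in a surface of bounded genus with boundedly many vortices of bounded width.
Every triangle of the embedded part bounds a face.
At most $a-1$ apex vertices have a neighbour in the embedded part outside the vortices.
\end{thm}

The \emph{depth} of a frame is the greatest number of disjoint paths in $J$ from $\Omega\cap I$ to $\Omega\setminus I$, taken over all connected parts $I$ of a cuff.
Put $D=3t+2$.

\begin{lem}\label{nests}
There are a frame of bounded depth and a smaller frame inside it, with the same set $Z$, such that the following hold.
The graph $K$ of the smaller frame is large, and its cuffs are cycles of $G$.
Each of them bounds an annulus together with a cuff of the first frame.
All its vertices have the same distance $L$ from that cuff, measured by curves, where $L$ is any prescribed sufficiently large constant.
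\end{lem}
\begin{proof}
Apply Theorem~\ref{DT} with $a=t-5$, using Lemma~\ref{nogrid}.
Discard those parts of the decomposition that contribute no new vertices, so that every clique summed over has at least $t$ vertices.
Such a clique contains no embedded vertex outside the vortices, for otherwise it would have at most $4+(t-6)$ vertices.

Some torso has large tree-width.
Its embedded part is a frame of bounded depth in that torso, where $Z$ is the set of the at most $t-6$ apex vertices from the last sentence of the theorem.
If it has no cuffs we are done.
Otherwise let the \emph{level} of a vertex be the least length of a curve from it to the boundary.
If all levels were bounded, the torso would have bounded tree-width~\cite[Lemmas~9 and~10]{DT}.
So the vertices of level greater than $\ell$ have a large component, for some large $\ell$.

Remove from the surface the closed faces that meet the boundary or a vertex of level less than $i$.
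Let $\Sigma_i$ be the remaining component that contains our large component.
As $i$ grows, the genus of $\Sigma_i$ does not increase.
While the genus is constant, neither does the number of ends, since each complementary component contains a cuff.
So both are constant for all bounded $i\ge i_0$, with $i_0\ge2$.
The parts between these levels are annuli, and each annulus contains a cycle at each level that runs around it.

Cut along these cycles at levels $i_0+1$ and $i_0+1+L$.
No edge of a clique summed over remains, so we obtain two frames in $G$.
It remains to bound the depth of the first.
We may do this in the torso, since paths through other parts can be replaced by edges of the torso.

Join the vertices of the new cuffs to the old cuffs by non-crossing curves of bounded length.
These curves fall into boundedly many classes of parallel curves.
Given a part $I$ of a new cuff, delete the vertices on the extreme curves of each class and on the curves at the ends of $I$.
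The rest of $I$ then lies in boundedly many bands, which contain no other vertices of the new cuffs and meet the old cuffs in boundedly many arcs.
Since the old depth is bounded, a bounded set separates these arcs from the rest of the old boundary.
\end{proof}

Let $p$ bound the depth of the first frame plus $|Z|+2$, and take $L>p+D$.
Let $C_0$ be a cuff of the smaller frame.
For $v\in C_0$, let $d^+(v)$ count the edges of that frame at $v$ that are not on $C_0$.
Let $d^-(v)$ count the edges at $v$ on the other side of $C_0$.
Then $d^+(v)+d^-(v)\ge4$.
Number the vertices of $C_0$ in order, and let $f(i)$ be the sum of $2-d^+(v)$ over the first $i$ of them.

\begin{lem}\label{monotone}
There is no large set of positions on which $f$ is non-decreasing.
\end{lem}
\begin{proof}
Suppose there is.
Let $K$ now be the graph of the first frame.
Join the chosen positions to the corresponding cuff of the first frame by non-crossing curves of distance $L$.
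Continue these curves by nested separators of $J$, chosen of minimum order, and add $Z$.
This gives nested separations of order at most $L+p$ of the part of $G$ behind $C_0$.
Between them, only vertices of $C_0$ have neighbours outside this part.

By Ramsey's theorem, either the annulus between any two of the curves contains more than $2L+2$ disjoint paths across it, or it never does.

In the second case, a bounded set separates a long arc of $C_0$ from the cuff.
Let $U$ be the plane graph that is cut off, and add a vertex joined to the arc.
All but boundedly many of the other vertices of $U$ have degree at least $6$.
On the arc we have $\sum(d^--2)\ge\sum(2-d^+)\ge0$.
So by Euler's formula the faces of $U$ have bounded length, and the vertices off the arc have bounded degree.
But every vertex of the arc is joined to the face containing the cuff by a curve of bounded length whose other vertices are off the arc.
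So the arc is bounded, a contradiction.

In the first case the curves are disjoint.
For $d<L$ let $C_d$ be a cycle around the annulus whose vertices have distance $d$ from $C_0$.
Each curve meets each $C_d$ once, so between the curves the $C_d$ are disjoint paths.
Apply extraction, with minimum order $q\le L+p$.

We claim that there is a linkage containing $C_0,\dots,C_D$ whose other paths lie behind $C_D$.
Otherwise the part behind $C_D$ has a separator $X$ of size at most $q-D-2<2(L-D-1)$.
It meets each $C_d$ with $d>D$, and some $C_d$ in a single vertex $x$.
Replace the part of $X$ in front of $C_d$ by a curve from $x$ to $C_0$ with $d$ further vertices.
This gives a separator of size less than $q$, which is impossible.

Apply Lemma~\ref{stable}, prescribing the lanes $C_0,\dots,C_{2t}$.
The paths across the annulus show that $C_0\dots C_D$ is a path in one component $\Gamma$.
By planarity, $C_0\dots C_{2t}$ is a pendant path.

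The lanes $C_{2t}$, $C_{2t+1}$ and $C_{2t+2}$ have degree $2$ as well.
Otherwise $\Gamma$ contains a tree with a leg of $2t$ lanes, attached to a lane that has $t$ further lanes in at least two branches.
This tree is $t$-mixing by Theorem~\ref{mix}(ii), which gives $K_t$.

Compress $\nu=C_{2t+1}$ first.
It stays between $C_{2t}$ and $C_{2t+2}$, and so within the annulus.
Compress the lanes behind it as in Lemma~\ref{nodes}.
Choose the sector between two of the original separations, and let $F_\nu$ count the edges from $\nu$ into the sheet behind it.

Suppose $F_\nu\gtrsim2n_\nu$.
If the segment behind $\nu$ ends in a leaf, this contradicts \eqref{euler}.
If it ends at a lane $\alpha$ of a node, then \eqref{euler} gives $F+N+n_\beta\ls2n_\alpha$, in the notation of Lemma~\ref{segments}.
As $F\ls n_\alpha+n_\beta+2N$, this end is poor.
The chain argument now leads away from $\nu$ and gives a contradiction.

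So $2n_\nu-F_\nu$ is large.
Hence the number of edges from $\nu$ towards $C_0$ exceeds $2n_\nu$ by a large amount.
Apply Euler's formula to the plane graph between $\nu$ and $C_0$.
It shows that $\sum(2-d^-)$, taken over the arc of $C_0$ in the sector, is large.
Therefore $\sum(d^+-2)$ is large too, contrary to the choice of the positions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{noclosed}, $G$ has large tree-width, so we have the frames of Lemma~\ref{nests}.
Euler's formula for the smaller frame shows that the sum of $2-d^+(v)$ over all its cuffs is bounded below.

On each cuff, $f$ increases by at most $2$ in a step.
By Lemma~\ref{monotone} it can therefore rise only by a bounded amount over any interval.
So $f$ is bounded above, its final value on each cuff is bounded below, and $f$ is bounded.
If a cuff were long, then $f$ would take some value a large number of times, contrary to Lemma~\ref{monotone}.
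So all cuffs have bounded length, and this contradicts Proposition~\ref{short}.
\end{proof}

\section{Discussion}

The proof gives no explicit value of $N$.
Making it effective would yield an enormous bound, because of the repeated use of Ramsey's theorem and of the structure theorem.
It would be interesting to know whether $N$ can be polynomial in $t$.
Our methods say nothing about small graphs, so J\o rgensen's conjecture itself remains open.

The full strength of $t$-connectivity is felt most in Section~\ref{sec:exact}.
There the tokens already give a $K_{t-1}$ minor, and what may be missing is a single edge, between two tokens or between two apexes.
A strip with the wrong graph $\Gamma$ need not supply that edge, and the section shows that such a strip cannot be $t$-connected.

The examples in~\cite{FKMPW} of large $(2k+1)$-connected graphs that are not $k$-linked are $(2k-4)$-apex.
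Theorem~\ref{main} suggests asking whether all sufficiently large examples are of this kind.

\end{document}
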